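\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Pp}{\mathsf{P}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Classifying the noises of Howitt--Warren flows]{Classifying the noises of Howitt--Warren flows of kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A stochastic flow of kernels is built from its $n$-point motions, and the noise that drives it appears only afterwards. We solve the isomorphism problem for the noises of all Howitt--Warren flows, that is, flows of sticky Brownian motions on the line. We also decide when one such flow can be driven by the noise of another. All sticky flows of Le Jan and Raimond turn out to have the same noise, whatever their stickiness and drift, and this noise drives every Howitt--Warren flow. In contrast, two Arratia flows have isomorphic noises only if their drifts agree up to sign. If the characteristic measure has no atoms in $(0,1)$, a complete invariant is an interval of speeds, taken up to reflection. The proof of necessity recovers the space variable from the time-indexed $\sigma$-fields.
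\end{abstract}

\maketitle

\section{Introduction}

A stochastic flow of kernels need not be driven by a process given in advance. In the theory of Y.~Le Jan and O.~Raimond \cite{LR1,LR2}, and in the recent construction of G.~Riabov \cite{Riabov}, the input is a consistent sequence of Feller transition functions and the output is a family $K=(K_{s,t}:s\leq t)$ of random kernels. The source of randomness is read off from the output. It consists of the $\sigma$-fields $\F_{s,t}$ generated by the flow between times $s$ and $t$, together with the time shifts. This object is a noise in the sense of B.~Tsirelson \cite{Ts98,Ts04}. To ask what drives a flow is to ask what its noise is, up to isomorphism.

For a smooth stochastic differential equation the answer is a white noise, and dimension is the only invariant. The simplest example of a different kind is the Arratia flow $\varphi$ of coalescing Brownian motions. Its noise is black \cite{TsSF,EF}: it contains no Brownian motion and no Poisson process. Black noises were discovered in \cite{TV}. They are also generated by sticky flows on the circle \cite{LR3}, by the directed landscape \cite{HP} and by the critical stochastic heat flow \cite{GT}.

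Much less is known about how black noises compare with each other. The standard invariants are derived from spectral sets \cite{Ts98,Ts04,WW}, and they leave simple questions open. For example,
\begin{equation}\label{eq:shear}
\varphi^\beta_{s,t}(x)=\varphi_{s,t}(x-\beta s)+\beta t
\end{equation}
is an Arratia flow with drift $\beta$. It generates the same $\sigma$-fields as $\varphi$, so spectral sets do not distinguish the two flows. But \eqref{eq:shear} does not commute with time shifts, so it is not an isomorphism of noises.

In this paper we solve the isomorphism problem for the flows of C.~Howitt and J.~Warren \cite{HW1,SSS}. Such a flow has a drift $\beta$ and a finite characteristic measure $\nu$ on $[0,1]$. Informally, an atom of mass moves as a Brownian motion and splits into a left part $1-q$ and a right part $q$ with intensity $\lambda(dq)=2\nu(dq)/(q(1-q))$. The class contains the Arratia flows ($\nu=0$), the erosion flows of \cite{HW2} ($\nu$ is carried by $\{0,1\}$) and the Le Jan--Raimond flows on the line ($\nu$ is a positive multiple of the Lebesgue measure).

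We prove that the values $q$ can be relabelled in a way that preserves $\lambda$, with a corresponding change of drift, without changing the noise (Theorem \ref{thm:suff}). We also prove that relabellings and the reflection of space account for all pairs of flows with isomorphic noises (Theorem \ref{thm:nec}). The same theorems describe when one flow is a non-anticipating stationary function of another. Here are three consequences.
\begin{enumerate}
\item All Le Jan--Raimond flows have isomorphic noises. This single noise drives every Howitt--Warren flow, including the Arratia flows.
\item Arratia flows with drifts $\beta$ and $\beta'$ have isomorphic noises if and only if $|\beta|=|\beta'|$.
\item The noise of an Arratia flow drives no Howitt--Warren flow with $\nu((0,1))>0$. In particular, the sticky noise and the coalescing noise are not isomorphic.
\end{enumerate}

The idea of relabelling has two sources. Tsirelson observed that the noise of a L\'evy process retains the rates of jumps but not their sizes \cite[Sec.~2a]{Ts04}. E.~Schertzer, R.~Sun and J.~Swart \cite{SSS} constructed Howitt--Warren flows from a Brownian web with Poisson marks $q$, extending the construction of the erosion flow from a web in \cite{HW2}. Their picture guided us, although our proofs do not use it.

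The harder direction is necessity. An isomorphism of noises respects only time, and is not assumed to be local in space or to commute with spatial translations. We show that it nevertheless induces an injective mapping of the line with approximate derivative $\pm1$ (Proposition \ref{prp:psi}). The drift and the splitting measure are then recovered from events of probability of order $\sqrt{\eps}$ in time intervals of length $\eps$.

Section \ref{sec:def} contains definitions, a lemma on pairs of sticky particles and the main results. In Section \ref{sec:suff} we construct countably many Howitt--Warren flows on one probability space, find when one of them is a function of the others, and prove Theorem \ref{thm:suff}. Section \ref{sec:nec} contains the proof of Theorem \ref{thm:nec}.

\section{Definitions, Preliminaries and Main Results}\label{sec:def}

\subsection{Stochastic flows of kernels and their noises}

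Stochastic flows of kernels are understood as in \cite{LR1,LR2,Riabov}. Every consistent sequence of Feller transition functions on a locally compact separable metric space is the sequence of $n$-point transition functions $\E\,\otimes_{i=1}^nK_{0,t}(x_i)$ of a flow $K$, which is unique in law. The flow is continuous in probability in $(s,t,x)$. We always take a measurable version, so that $K_{r,t}(x)=K_{r,s}K_{s,t}(x)$ a.s.\ \cite[Th.~2.1, Th.~2.2]{Riabov}.

Let $\F^K_{s,t}$ be the completed $\sigma$-field generated by all $K_{u,v}(x)$ with $s\leq u\leq v\leq t$. These $\sigma$-fields and the time shifts form the noise $\N(K)$.

\begin{dfn}
We write $\N(K')\preceq\N(K)$ if $K$ and $K'$ can be defined on one probability space so that their joint law is invariant under time shifts and $\F^{K'}_{s,t}\subset\F^K_{s,t}$ for all $s\leq t$. We write $\N(K')\cong\N(K)$ if this can be done with $\F^{K'}_{s,t}=\F^K_{s,t}$.
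\end{dfn}

The second relation is the isomorphism of noises, and the first is the isomorphism of $\N(K')$ with a subnoise of $\N(K)$. We will also use filtering \cite[Sec.~3]{LR1}: if $(\mathcal{G}_{s,t})$ is a subnoise of $\N(K)$, then $\E[K_{s,t}(x)|\mathcal{G}_{s,t}]$ has a version that is a stochastic flow of kernels.

\subsection{Howitt--Warren flows}

Let $\beta\in\R$ and let $\nu$ be a finite measure on $[0,1]$. Attach independent variables $\omega$ with law $\mu_h$ on $[0,1]$ to the sites of the lattice $\{(x,t)\in\mathbb{Z}^2:x+t\text{ is even}\}$. Given these variables, $n$ particles move independently. Each steps to the right with the probability $\omega$ of its current site, and to the left otherwise. Assume that, as $h\to0$,
\begin{equation}\label{eq:HW}
h^{-1}\int(2q-1)\mu_h(dq)\to\beta,\qquad h^{-1}q(1-q)\mu_h(dq)\to\nu(dq)\ \text{ weakly}.
\end{equation}
Scale space by $h$ and time by $h^2$. For convergent starting points the $n$-point motions then converge in law to a consistent sequence of Feller processes that depends only on $(\beta,\nu)$; see \cite{HW1} and \cite[Sec.~1.3, App.~A]{SSS}. The corresponding flow is the Howitt--Warren flow with parameters $(\beta,\nu)$.

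Its one-point motion is a Brownian motion with drift $\beta$. For $\nu=0$ it is a flow of mappings, the Arratia flow with drift $\beta$. The reflection $x\mapsto-x$ does not change the noise. It replaces $(\beta,\nu)$ with $(-\beta,\check\nu)$, where $\check\nu$ is the image of $\nu$ under $q\mapsto1-q$.

Put
$$
\lambda(dq)=\frac{2\nu(dq)}{q(1-q)}\ \text{ on }(0,1),\qquad \alpha=\beta-2\nu(\{0\})+2\nu(\{1\}).
$$
A Borel function $f:(0,1)\to[0,1]$ is called \emph{admissible} if $\int|f(q)-q|\lambda(dq)<\infty$. For such $f$ we set
$$
b(f)=\alpha+\int(f(q)-q)\lambda(dq).
$$
Let $A_0=[\frac12,1)$. The indicator of a Borel set $A\subset(0,1)$ is admissible exactly when $\lambda(A\triangle A_0)<\infty$. Denote the family of these sets by $\A$, and write $b(A)=b(1_A)$. Modulo null sets, $\A$ is a complete metric space under $d(A,B)=\lambda(A\triangle B)$, and $b$ is $1$-Lipschitz on it. Objects related to a second pair $(\beta',\nu')$ carry a prime.

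\begin{dfn}
A \emph{relabelling} from $(\beta,\nu)$ to $(\beta',\nu')$ is an admissible function $\Phi:(0,1)\to[0,1]$ such that $b(\Phi)=\alpha'$ and
\begin{equation}\label{eq:image}
\lambda(\Phi^{-1}(S))=\lambda'(S)\ \text{ for all Borel }S\subset(0,1).
\end{equation}
It is \emph{invertible} if it is an isomorphism mod $0$ of $((0,1),\lambda)$ onto $((0,1),\lambda')$.
\end{dfn}

\begin{rem}\label{rem:level}
Let $\Phi$ satisfy \eqref{eq:image} and let $r\in(0,1)$. Then $\int(1_{\Phi\geq r}-\Phi)d\lambda=\int(1_{q\geq r}-q)\lambda'(dq)$, and both integrals converge absolutely. So $\Phi$ is a relabelling if and only if $\{\Phi\geq r\}\in\A$ and $b(\{\Phi\geq r\})=b'([r,1))$.
\end{rem}

\subsection{Sticky pairs}

We use the following consequence of Lebesgue's differentiation theorem and conditional dominated convergence. If $\gamma$ is a bounded process, predictable in a filtration $(\F_s)$, then for almost all $s$
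\begin{equation}\label{eq:diff}
\lim_{t\to0}\frac1t\,\E\Big[\int_s^{s+t}\gamma_r\,dr\,\Big|\,\F_s\Big]=\gamma_s\quad\text{a.s.}
\end{equation}

Let $(X_1,X_2)$ be a Feller process in $\R^2$ that is invariant under translations along the diagonal. Assume that, for every starting point, $X_i$ is a Brownian motion with drift $\beta_i$. Put $Z=X_2-X_1$. We call the process a \emph{sticky pair} with rates $\theta_\pm\in[0,\infty)$ if, as $t\to0$,
\begin{equation}\label{eq:cov}
t^{-1}\mathrm{Cov}(X_1(t),X_2(t))\to1_{x_1=x_2}\ \text{ for every starting point }(x_1,x_2),
\end{equation}
and $t^{-1}\E Z_t^\pm\to\theta_\pm$ when $Z_0=0$.

Denote $\mathbb{H}=\{w\in\R^2:w_1<w_2\}$, and let $g_t$ be the centered Gaussian density of variance $t$. Throughout the paper
$$
\Q_\eps=\eps^{-3/2}\,ds\otimes\Pp\quad\text{on }[0,\eps]\times\Omega.
$$

\begin{lem}\label{lem:pair}
For a sticky pair
\begin{equation}\label{eq:sde}
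d\langle X_1,X_2\rangle_t=1_{Z_t=0}\,dt,\qquad dZ_t^+=1_{Z_t>0}\,dZ_t+\theta_+1_{Z_t=0}\,dt.
\end{equation}
If $X_1(0)=X_2(0)=x$, then the following statements hold.
\begin{enumerate}
\item $\Pp\{Z_t\neq0\}=O(t^{1/2})$ and $\E Z_t^2=O(t^{3/2})$ as $t\to0$.
\item The image of $1_{Z_s>0}\Q_\eps$ under $\eps^{-1/2}(X_1(s)-x,X_2(s)-x)$ converges in total variation to $\theta_+\mathfrak{n}$ as $\eps\to0$. Here $\mathfrak{n}$ is a universal absolutely continuous measure on $\mathbb{H}$ of total mass $\kappa\in(0,\infty)$. In particular, $\Q_\eps\{Z_s\neq0\}\to\kappa(\theta_++\theta_-)$.
\item If $\beta_1=\beta_2$, the function $t\mapsto\E Z_t^+$ is determined by $\theta_\pm$.
\end{enumerate}
\end{lem}

\begin{proof}
The first equality in \eqref{eq:sde} follows from \eqref{eq:diff} and \eqref{eq:cov}. Let $\ell$ be the local time of $Z$ at zero. By Tanaka's formula $\E_0\ell_t=O(t)$. By the strong Markov property $\E_z\ell_t\leq\Pp_z\{Z\text{ hits }0\text{ before }t\}\,\E_0\ell_t$. So $t^{-1}(\E_zZ_t^+-z^+)$ converges boundedly to $G(z)=(\beta_2-\beta_1)1_{z>0}+\theta_+1_{z=0}$. By the Markov property $Z_t^+-\int_0^tG(Z_s)ds$ is a martingale. Comparison with Tanaka's formula gives the second equality.

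Let $\phi\in C_c^\infty(\mathbb{H})$. Let $u(r,a,z)$ be the expectation of $\phi$ at time $r$ for two independent Brownian motions with drifts $\beta_1,\beta_2$, killed when they meet, whose starting points have sum $a$ and difference $z\geq0$. By the reflection principle $u$ is smooth up to the boundary $z=0$, where it vanishes. Apply It\^o's formula to $u(t-s,X_1(s)+X_2(s),Z_s^+)$. The only finite variation term that remains is $\theta_+\partial_zu\,1_{Z_s=0}ds$. Computing $\partial_zu$ at $z=0$, we get
\begin{equation}\label{eq:exit}
\E\phi(X_1(t),X_2(t))=\theta_+\E\int_0^t1_{Z_s=0}\int_{\mathbb{H}}k_{t-s}(w)\,\phi(w_1+X_1(s),w_2+X_1(s))\,dw\,ds,
\end{equation}
where $k_r(w)=r^{-1}(w_2-w_1)g_r(w_1-\beta_1r)g_r(w_2-\beta_2r)$. This is an equality of measures on $\mathbb{H}$, and a symmetric one holds on $\{w_1>w_2\}$.

The integral of $k_r$ over $\mathbb{H}$ is $O(r^{-1/2})$. This gives the first estimate in (1), and the second follows from \eqref{eq:sde}. By (1), omitting the indicator in \eqref{eq:exit} changes the measure in (2) by $O(\sqrt\eps)$. After scaling, the drifts become $\sqrt\eps\beta_i$, and (2) follows from Scheff\'e's lemma and dominated convergence.

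If $\beta_1=\beta_2$, the function $p(t)=\Pp\{Z_t=0\}$ solves
$$
1-p(t)=(\theta_++\theta_-)\int_0^t(\pi(t-s))^{-1/2}p(s)\,ds.
$$
This Volterra equation has only one bounded solution, and $\E Z_t^+=\theta_+\int_0^tp(s)ds$.
\end{proof}

\subsection{Main results}

Let $K$ and $K'$ be Howitt--Warren flows with parameters $(\beta,\nu)$ and $(\beta',\nu')$.

\begin{thm}\label{thm:suff}
If there is a relabelling from $(\beta,\nu)$ to $(\beta',\nu')$ or to $(-\beta',\check\nu')$, then $\N(K')\preceq\N(K)$. If the relabelling is invertible, then $\N(K')\cong\N(K)$.
\end{thm}

\begin{thm}\label{thm:nec}
If $\N(K')\preceq\N(K)$, then there is a relabelling from $(\beta,\nu)$ to $(\beta',\nu')$ or to $(-\beta',\check\nu')$. If $\N(K')\cong\N(K)$, then it can be chosen invertible.
\end{thm}

The criterion is explicit in terms of the \emph{interval of speeds}
$$
I=\Big\{w\in\R:\ \alpha-\int q\,\lambda(dq)\leq w\leq\alpha+\int(1-q)\lambda(dq)\Big\}.
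$$
When $\nu(\{0,1\})=0$, its endpoints are the left and right speeds of \cite{SSS}.

\begin{cor}\label{cor:speeds}
Assume that $\nu$ has no atoms in $(0,1)$. Then $\N(K')\preceq\N(K)$ if and only if $I'\subset I$ or $-I'\subset I$. If $\nu'$ also has no atoms in $(0,1)$, then $\N(K')\cong\N(K)$ if and only if $I'=I$ or $-I'=I$.
\end{cor}

\begin{proof}
Reflection turns $I'$ into $-I'$. Put $v(r)=b([r,1))$. This function is non-increasing and left-continuous, and $I$ is the smallest closed interval containing its values. Since $b(\A)\subset I$, Remark \ref{rem:level} shows that a relabelling from $(\beta,\nu)$ to $(\beta',\nu')$ exists only if $I'\subset I$. The inverse of an invertible relabelling is a relabelling, so in that case $I'=I$.

Conversely, let $I'\subset I$. As $\lambda$ has no atoms, $v$ is an isomorphism of $((0,1),\lambda)$ onto $I$ with the Lebesgue measure, and $b(\{v\leq w\})=w$ for $w\in I$. Put $\Phi(q)=\sup\{r\in(0,1):v'(r)\geq v(q)\}$, with $\sup\varnothing=0$. Then $\{\Phi\geq r\}=\{v\leq v'(r)\}$. This gives \eqref{eq:image}, and $\Phi$ is a relabelling by Remark \ref{rem:level}. If $I'=I$ and $\lambda'$ has no atoms, then $\Phi=(v')^{-1}\circ v$ is invertible.
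\end{proof}

For an Arratia flow $I=\{\beta\}$, and for a Le Jan--Raimond flow $I=\R$. This gives the three statements of the Introduction. For $\nu=\theta\,dq$ and $\nu'=\theta'\,dq$ the relabelling is
$$
\frac{\Phi(q)}{1-\Phi(q)}=e^{(\beta'-\beta)/(2\theta')}\Big(\frac{q}{1-q}\Big)^{\theta/\theta'}.
$$

\section{Proof of Theorem \ref{thm:suff}}\label{sec:suff}

\subsection{Stochastic flow of kernels in $\R\times J$}

A \emph{type} is a triple $j=(f_j,e_j^0,e_j^1)$, where $f_j$ is admissible and $e_j^0,e_j^1\geq0$. Let $J$ be an at most countable set of types. Let $R$ be a polynomial in finitely many of the variables $(q_j)_{j\in J}$ that vanishes at $\mathbf{0}=(0,0,\ldots)$ and at $\mathbf{1}=(1,1,\ldots)$. Put
$$
\Lambda(R)=\int R((f_j)_{j\in J})\,d\lambda+\sum_j\big(e_j^0\partial_jR(\mathbf{0})-e_j^1\partial_jR(\mathbf{1})\big).
$$
The integrand is bounded by a multiple of $q(1-q)+\sum|f_j(q)-q|$, where the sum is over the variables of $R$. So the integral converges.

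\begin{prp}\label{prp:joint}
There is a stochastic flow of kernels in $\R\times J$ that preserves types and is invariant in law under translations of $\R$. Its components $K^j$ have the following properties.
\begin{enumerate}
\item $K^j$ is the Howitt--Warren flow with drift $\beta_j=b(f_j)+e_j^0-e_j^1$ and characteristic measure $\frac12\big(q(1-q)\,\lambda\circ f_j^{-1}(dq)+e_j^0\delta_0+e_j^1\delta_1\big)$.
\item Divide finitely many particles into groups, no two of which have a common starting position. Then the joint law of the groups at time $t$ is within $O(t^2)$, in total variation, of the product of their laws.
\item Let $F_t^j(z)=K_{0,t}^j(0,(z,\infty))$. For $R$ as above,
$$
\E\int_\R R((F^j_t(z))_{j\in J})\,dz=t\Lambda(R)+o(t),\quad t\to0.
$$
\item Two particles of types $i,j$ form a sticky pair with $\theta_+=\Lambda(q_j(1-q_i))$ and $\theta_-=\Lambda(q_i(1-q_j))$.
\end{enumerate}
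\end{prp}

\begin{proof}
Choose compact intervals $L_h\uparrow(0,1)$ with $h\lambda(L_h)\to0$ as $h\to0$. Attach independent marks $u\in[0,1]$ to the sites of the even lattice, with the law $\frac h2\lambda|_{L_h}+p_0\delta_0+p_1\delta_1$. The numbers $p_0,p_1$ are fixed by the total mass and by the condition $\E(2u-1)=h\alpha$. Both tend to $\frac12$. Put
$$
\omega^j=f_j(u)\text{ if }0<u<1,\qquad \omega^j=he_j^0\text{ if }u=0,\qquad \omega^j=1-he_j^1\text{ if }u=1.
$$
For any finite set of types these are probabilities once $h$ is small. Given the marks, particles move independently, and a particle of type $j$ steps to the right with probability $\omega^j$. The law of $\omega^j$ satisfies \eqref{eq:HW} with the parameters in (1), and
\begin{equation}\label{eq:Lambda}
2h^{-1}\E R((\omega^j)_{j\in J})\to\Lambda(R).
\end{equation}

Realize the steps of each particle with its own uniform variables attached to the sites. If the starting point of one particle is changed, its two trajectories stay ordered and their mean distance is constant, while the other particles are not affected. So the rescaled transition operators do not increase Lipschitz constants for the $\ell^1$-norm. Each particle is a simple random walk with rescaled drift $O(1)$.

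By the Arzel\`a--Ascoli theorem, along some sequence $h\to0$ the transition operators converge on bounded Lipschitz functions, locally uniformly in time and space, for all finite lists of types. By local uniformity and tightness the limits satisfy the Chapman--Kolmogorov equation. They are consistent, commute with translations, preserve Lipschitz functions and have Brownian marginals. So they are Feller, and they define a flow in $\R\times J$ that satisfies (1).

Let $r$ be the least distance between starting positions of different groups. The groups use disjoint sets of marks until some particle has moved by $r/3$. By Doob's inequality for the fourth moment, this happens before time $t$ with probability $O(t^2)$. The total variation distance is lower semicontinuous under weak convergence, and (2) follows.

For a non-empty set $G$ of particles with types $j_i$, let $R_G=1-\prod_{i\in G}(1-q_{j_i})$ and $\phi(G)=2\E R_G(\omega)-1$. By \eqref{eq:Lambda}, applied to $R_G-q_j$, the ratio $\phi(G)/h$ has a finite limit. The conditional mean of one step of $\max_{i\in G}X_i$ is $\phi(G')$, where $G'$ is the set of particles at the maximum.

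Start all particles from $0$ and rescale. The difference $Z$ of two particles then satisfies $\E|Z_t|=O(t)$ and $\E Z_t^4=O(t^2)$, uniformly in $h$. By H\"older's inequality $\E Z_t^2=O(t^{4/3})$. Particles at different sites make independent steps, so the expected time before $t$ at which not all particles coincide is $O(t^{4/3})$. Therefore
$$
\E\max_{i\in G}X_i(t)=t\phi(G)/h+O(t^{4/3}),\qquad t\in h^2\mathbb{N}.
$$
The polynomial $R$ can be written as $\sum a_GR_G$ with $\sum a_G=0$. The left-hand side in (3) equals $\sum a_G\E\max_{i\in G}X_i(t)$ for the limiting motion, while $\sum a_G\phi(G)=2\E R(\omega)$. So (3) follows from \eqref{eq:Lambda} and uniform integrability.

Condition \eqref{eq:cov} holds on the diagonal because $\E Z_t^2=O(t^{4/3})$. It holds off the diagonal by (2) and the Cauchy--Schwarz inequality. Finally, $\E Z_t^+=\E\int F^j_t(1-F^i_t)dz$ when $Z_0=0$, which gives (4).
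\end{proof}

Denote $m_t^j(x)=\int(z-x-\beta_jt)K^j_{0,t}(x,dz)$. Condition \eqref{eq:cov} says that
\begin{equation}\label{eq:means}
\E\,m_t^i(x_1)m_t^j(x_2)=t1_{x_1=x_2}+o(t),\quad\text{so that}\quad \sup_x\E\big(m_t^i(x)-m_t^j(x)\big)^2=o(t).
\end{equation}

\subsection{Measurability of one component with respect to others}

\begin{prp}\label{prp:meas}
Let $j\in J$ and $\varnothing\neq J_0\subset J$. Assume that there are polynomials $P_n$ in the variables $(q_i)_{i\in J_0}$ with $P_n(\mathbf{0})=0$, $P_n(\mathbf{1})=1$ and
$$
\int\big(f_j-P_n((f_i)_{i\in J_0})\big)^2d\lambda\to0.
$$
Then $\F^{K^j}_{s,t}\subset\mathcal{G}_{s,t}:=\bigvee_{i\in J_0}\F^{K^i}_{s,t}$ for all $s\leq t$.
\end{prp}

\begin{proof}
Let $\hat K$ be obtained by filtering $K^j$ with respect to $(\mathcal{G}_{s,t})$, and mark with a hat everything related to $\hat K$. Put $V_t=\E\int(F^j_t-\hat F_t)^2dz$. Conditional expectation is the best approximation in $L^2$. So Proposition \ref{prp:joint}(3), applied to $R=(q_j-P_n)^2$, gives
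$$
\limsup_{t\to0}t^{-1}V_t\leq\Lambda((q_j-P_n)^2)=\int\big(f_j-P_n((f_i)_{i\in J_0})\big)^2d\lambda.
$$
Hence $V_t=o(t)$.

Let $Z$ and $\hat Z$ be the differences of the two-point motions of $K^j$ and $\hat K$, started from the diagonal. Then
\begin{equation}\label{eq:V}
\E\hat Z_t^\pm=\E\int\hat F_t(1-\hat F_t)\,dz=\E Z_t^\pm+V_t.
\end{equation}
Take $i\in J_0$. Since $m_t^i(x)$ is $\mathcal{G}_{0,t}$-measurable, \eqref{eq:means} implies $\E(\hat m_t(x)-m_t^i(x))^2=o(t)$. So the two-point motion of $\hat K$ satisfies \eqref{eq:cov}. By \eqref{eq:V} it is a sticky pair with the same rates as the two-point motion of $K^j$.

Lemma \ref{lem:pair}(3) and \eqref{eq:V} now give $V_t=0$ for every $t$. Thus $K^j_{0,t}(0)$ is $\mathcal{G}_{0,t}$-measurable. The result follows from invariance under translations of space and time.
\end{proof}

We now prove Theorem \ref{thm:suff}. After a reflection we may assume that $\Phi$ is a relabelling from $(\beta,\nu)$ to $(\beta',\nu')$. Take the two types
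$$
(q,\,2\nu(\{0\}),\,2\nu(\{1\})),\qquad(\Phi,\,2\nu'(\{0\}),\,2\nu'(\{1\})).
$$
The corresponding components have the laws of $K$ and $K'$. The measure $q^2(1-q)^2\lambda(dq)$ is finite, so polynomials divisible by $q(1-q)$ are dense in $L^2(\lambda)$. Since $\Phi-q\in L^2(\lambda)$, Proposition \ref{prp:meas} gives $\F^{K'}_{s,t}\subset\F^K_{s,t}$. If $\Phi$ is invertible, then $\Phi^{-1}-q\in L^2(\lambda')$, and the same argument gives the opposite inclusion. \qed

\subsection{Arratia flows $X^A$}\label{subsec:webs}

The next two lemmas prepare the proof of Theorem \ref{thm:nec}. For $n\geq1$ let $S_n=[2^{-n},1-2^{-n})$. The intervals $[i2^{-n},(i+1)2^{-n})\subset S_n$ are called \emph{cells} of rank $n$. Let $\A_n$ be the finite family of all unions of $[1-2^{-n},1)$ with some cells of rank $n$. These families increase, and $\A_\infty=\bigcup_n\A_n$ is dense in $\A$.

Apply Proposition \ref{prp:joint} to the type of $K$ and the types $(1_A,0,0)$, $A\in\A_\infty$. The component of type $(1_A,0,0)$ is an Arratia flow with drift $b(A)$. We write it as a flow of mappings $X^A_{s,t}$. Trajectories of $X^A$ and $X^B$ form a sticky pair with rates $\theta_+=\lambda(B\setminus A)$ and $\theta_-=\lambda(A\setminus B)$.

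\begin{lem}\label{lem:generate}
The flows $X^A$, $A\in\A_\infty$, together generate the same $\sigma$-fields as $K$.
\end{lem}

\begin{proof}
Each $X^A$ is measurable with respect to $K$ by the argument just given. Conversely, $q-1_{A_0}\in L^2(\lambda)$ is a limit of linear combinations of the indicators $1_C=1_{A_0\cup C}-1_{A_0\setminus C}$ of cells. So Proposition \ref{prp:meas} applies.
\end{proof}

Let $C$ be a cell of rank $n$. We say that a configuration $(x_A)_{A\in\A_n}$ is \emph{split along} $C$ if there are $u<v$ such that $x_A=v$ when $A\supset C$, and $x_A=u$ otherwise.

\begin{lem}\label{lem:split}
Fix $n$ and $x$. Outside a set whose $\Q_\eps$-measure tends to zero as $\eps\to0$, the configuration $(X^A_{0,s}(x))_{A\in\A_n}$ is either constant or split along a cell of rank $n$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:pair}(2), the set where two trajectories are at a distance in $(0,\delta\sqrt\eps)$ has limiting $\Q_\eps$-measure that tends to zero with $\delta$. So we fix $\delta$ and consider only configurations in which all non-zero distances are at least $\delta\sqrt\eps$.

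Take three of the trajectories, and put $u=(X_2-X_1)^+$, $v=(X_3-X_2)^+$. By \eqref{eq:sde}, $u$ and $v$ have bounded drifts, and
$$
d\langle u\rangle=2\cdot1_{u>0}\,ds,\quad d\langle v\rangle=2\cdot1_{v>0}\,ds,\quad d\langle u,v\rangle=-1_{u>0,v>0}\,ds.
$$
The second order terms in It\^o's formula for $uv(u+v)$ cancel. By Lemma \ref{lem:pair}(1),
$$
\E\,u_sv_s(u_s+v_s)\leq\mathrm{const}\int_0^s\E(u_r^2+v_r^2)\,dr=O(s^{5/2}).
$$
Hence $\Q_\eps\{u\geq\delta\sqrt\eps,\ v\geq\delta\sqrt\eps\}=O(\sqrt\eps)$. This excludes configurations with three distinct values.

Let $\pi$ be a non-empty proper subfamily of $\A_n$ that is not of the form $\{A:A\supset C\}$. For $R=\prod_{A\in\pi}q_A\prod_{A\in\A_n\setminus\pi}(1-q_A)$ we have $\Lambda(R)=0$. By Proposition \ref{prp:joint}(3),
$$
\E\Big(\min_{A\in\pi}X^A_{0,s}(x)-\max_{A\in\A_n\setminus\pi}X^A_{0,s}(x)\Big)^+=o(s).
$$
By Markov's inequality, the $\Q_\eps$-measure of the set where this gap is at least $\delta\sqrt\eps$ tends to zero.
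\end{proof}

\section{Proof of Theorem \ref{thm:nec}}\label{sec:nec}

Let $K$ and $K'$ be jointly stationary in time, with $\F^{K'}_{s,t}\subset\F^K_{s,t}$. By Lemma \ref{lem:generate} the flows $X^A$, $A\in\A_\infty$, are functions of $K$, so they are defined on the same probability space. Let $Y^B$, $B\in\A'_\infty$, be the Arratia flows obtained in the same way from $K'$.

An \emph{$X$-trajectory} is a continuous version of a process $t\mapsto X^A_{s,t}(x)$ with deterministic $A$, $s\geq0$ and $x$. We define $Y$-trajectories similarly. We work in the usual augmentation $(\F_t)$ of the filtration $(\F^K_{0,t})$. In this filtration every trajectory is a Brownian motion with drift. Every finite collection of trajectories of both kinds is a Markov process, homogeneous in time between the starting times.

We enumerate as $X_1,X_2,\ldots$ the $X$-trajectories with rational $s\in[0,1)$ and rational $x$. Restricted to $[0,1]$, they generate $\F^K_{0,1}$. The Lebesgue measure of a set $S$ is denoted by $|S|$.

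\subsection{Functionals of finitely many trajectories}

\begin{lem}\label{lem:orth}
Let $\mathbf{X}$ be a finite collection of $X$-trajectories. Let $N$ be a continuous martingale with $N_0=0$ and $d\langle N\rangle_s\leq ds$ that has zero covariation with each of them. Then $\E[N_t|\mathbf{X}]=0$.
\end{lem}

\begin{proof}
It suffices to show that $\E[N_tF]=0$ for $F=\prod_lf_l(\mathbf{X}_{t_l})$. Here $0=t_0<t_1<\ldots$ is a finite sequence containing $t$ and all starting times, and $f_l$ is a bounded Lipschitz function of the trajectories started by time $t_l$.

For an Arratia flow $\E|X^A_{r,s}(x)-X^A_{r,s}(x')|=|x-x'|$. So for $s\in[t_l,t_{l+1}]$ we have $\E[F|\F_s]=\zeta u(s,\mathbf{X}_s)$, where $\zeta$ is bounded and $\F_{t_l}$-measurable, and the functions $u(s,\cdot)$ are uniformly bounded and uniformly Lipschitz. For any partition $(s_k)$ of this interval
\begin{equation}\label{eq:sum}
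\E[F(N_{t_{l+1}}-N_{t_l})]=\sum_k\E\big[\zeta u(s_{k+1},\mathbf{X}_{s_{k+1}})(N_{s_{k+1}}-N_{s_k})\big].
\end{equation}

On an extension of the probability space $d\mathbf{X}=\mathbf{b}\,ds+\Sigma\,dW$, where $\mathbf{b}$ is constant, $\Sigma$ is bounded and predictable, and $W$ is a Brownian motion with $\langle W,N\rangle=0$. Approximate $\Sigma$ within $\delta$ in $L^2(ds\otimes\Pp)$ by a simple process with values $\Sigma_k$ on a partition $(s_k)$. In \eqref{eq:sum} replace $\mathbf{X}_{s_{k+1}}$ with
$$
\mathbf{X}_{s_k}+\mathbf{b}(s_{k+1}-s_k)+\Sigma_k(W_{s_{k+1}}-W_{s_k}).
$$
By the Lipschitz bound and the Cauchy--Schwarz inequality the sum changes by $O(\delta)$. Each new term is zero: given $\F_{s_k}$, a bounded function of the increment of $W$ is a constant plus a stochastic integral with respect to $W$. Let $\delta\to0$ and sum over $l$.
\end{proof}

\subsection{Mapping $\psi$}

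Let $m_t$ and $m_t'$ be the centered means of $K$ and $K'$, as in \eqref{eq:means}. The function
$$
c_t(x,y)=t^{-1}\E\,m_t(x)m_t'(y)
$$
is continuous. Let $c(x,y)$ be its limit as $t\to0$ if the limit exists, and $0$ otherwise.

By \eqref{eq:means}, the variables $t^{-1/2}m_t(x)$ with distinct $x$ are asymptotically orthonormal, and the same holds for $m_t'$. Bessel's inequality gives
\begin{equation}\label{eq:Bessel}
\sum_xc(x,y)^2\leq1\ \text{ for all }y,\qquad\sum_yc(x,y)^2\leq1\ \text{ for all }x.
\end{equation}
So the Borel set $\Gamma=\{|c|=1\}$ is the graph $\{(\psi(y),y):y\in D\}$ of an injective mapping $\psi:D\to\R$. Both $D$ and $\psi$ are Borel \cite[Th.~15.1]{Kechris}. Put $\sigma(y)=c(\psi(y),y)\in\{-1,1\}$. For $y\notin D$ we set $\psi(y)=\infty$.

\begin{prp}\label{prp:psi}
\begin{enumerate}
\item For an $X$-trajectory $X$ and a $Y$-trajectory $Y$,
$$
d\langle X,Y\rangle_s=\sigma(Y_s)1_{X_s=\psi(Y_s)}\,ds.
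$$
The expected occupation measure of $(X,Y)$ is absolutely continuous on $\R^2\setminus\Gamma$.
\item Let $Y$ start at time $0$, let $\mathbf{X}$ be a finite collection of $X$-trajectories, and let $F$ be an integrable functional of $\mathbf{X}$. Then
\begin{equation}\label{eq:attach}
\int_0^t\Pp\{\text{no trajectory of }\mathbf{X}\text{ is at }\psi(Y_s)\text{ at time }s\}\,ds\leq2\sqrt t\,\E|Y_t-F|.
\end{equation}
\item The set $D$ has full Lebesgue measure, and $\psi$ has approximate derivative $\sigma(y)$ at every $y\in D$.
\end{enumerate}
\end{prp}

\begin{proof}
(1) Write $d\langle X,Y\rangle_s=\gamma_sds$, $|\gamma|\leq1$. By \eqref{eq:means}, replacing $m_t$ and $m'_t$ with the centered increments of $X^A$ and $Y^B$ changes $c_t$ by $o(1)$, uniformly in $(x,y)$. So \eqref{eq:diff} gives $\gamma_s=c(X_s,Y_s)$ for almost all $(s,\omega)$.

We use a consequence of Krylov's estimate \cite[Ch.~2, \S2]{Krylov}. If $M$ is a continuous martingale in $\R^2$ with $d\langle M\rangle_s=a_sds$ and bounded $a$, then $\int(\det a_s)^{1/3}1_S(s,M_s)ds=0$ a.s.\ for every Borel null set $S\subset\R\times\R^2$. Apply it to $(X,Y)$ with the constant drifts subtracted. We find that the occupation measure of $(X,Y)$ over the times when $|\gamma|<1$ is absolutely continuous. By \eqref{eq:Bessel} the set $\{c\neq0\}$ has countable sections, so it is null. Hence $\gamma\in\{0,\pm1\}$ almost everywhere, and (1) follows.

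(2) Let $N$ be the integral of the indicator of the event in \eqref{eq:attach} with respect to the martingale part of $Y$. The left-hand side of \eqref{eq:attach} is $\E\langle N\rangle_t$. Let $\tau$ be the first time when $|N|=\sqrt t$. By (1), Lemma \ref{lem:orth} applies to $N$ stopped at $\tau$. So
$$
\E\langle N\rangle_{t\wedge\tau}=\E[N_{t\wedge\tau}Y_t]=\E[N_{t\wedge\tau}(Y_t-F)]\leq\sqrt t\,\E|Y_t-F|.
$$
Moreover, $\E(\langle N\rangle_t-\langle N\rangle_{t\wedge\tau})\leq t\Pp\{\tau\leq t\}\leq\E\langle N\rangle_{t\wedge\tau}$.

(3) Apply (2) with $t=1$ to $X_1,\ldots,X_p$, and let $p\to\infty$. Since $Y_1$ is $\F^K_{0,1}$-measurable, the right-hand side can be made arbitrarily small. So, for almost all $s\in[0,1]$,
\begin{equation}\label{eq:index}
\iota_s:=\min\{i:X_i(s)=\psi(Y_s)\}<\infty\quad\text{a.s.}
\end{equation}
In particular $D$ has full measure.

Let $y\in D$, and start $Y$ and $X$ at time $0$ from $y$ and $\psi(y)$. Since $c_s(\psi(y),y)\to\sigma(y)$, we have $\E(X_s-\psi(y)-\sigma(y)(Y_s-y))^2=o(s)$. By (1) we also have $t^{-1}\int_0^t\Pp\{X_s=\psi(Y_s)\}ds\to1$. Hence, for every $a>0$,
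$$
\frac1t\int_0^t\Pp\big\{|\psi(Y_s)-\psi(y)-\sigma(y)(Y_s-y)|>a\sqrt t\big\}\,ds\to0,\quad t\to0.
$$
The law of $Y_s-y$, averaged over $s\leq t$, has density at least $\mathrm{const}/\sqrt t$ on $[-\sqrt t,\sqrt t]$. So the approximate derivative at $y$ is $\sigma(y)$.
\end{proof}

Reflecting $K'$ replaces $c(x,y)$ with $-c(x,-y)$. We may therefore assume that $\{\sigma=1\}$ has positive measure, and we will construct a relabelling from $(\beta,\nu)$ to $(\beta',\nu')$.

By Whitney's theorem \cite[Th.~3.1.16]{Federer}, a function that is approximately differentiable almost everywhere coincides with a $C^1$ function outside a set of arbitrarily small measure. Together with Egorov's theorem, this gives a compact set $E\subset D$ with $|E|>0$ and diameter less than $1$, such that
\begin{itemize}
\item[(E1)] $c_t(\psi(y),y)\to1$ uniformly in $y\in E$;
\item[(E2)] on $E$ the mapping $\psi$ coincides with a $C^1$ diffeomorphism of $\R$ whose derivative equals $1$ on $E$.
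\end{itemize}
In particular $\psi:E\to\psi(E)$ preserves the Lebesgue measure. We fix $E$. Until Section \ref{subsec:Phi} we also fix $B\in\A'_\infty$.

\subsection{Approximating procedure}

For a finite list $\mathbf{x}=((A_i,x_i))_i$ of labels and positions put
$$
\Delta_t(\mathbf{x},y)=\inf_f\E\big|Y^B_{0,t}(y)-f\big((X^{A_i}_{0,t}(x_i))_i\big)\big|,
$$
where $f$ runs over Borel functions. A fixed countable family of bounded continuous $f$ gives the same infimum, so $\Delta_t$ is Borel. For $y\in D$ let $\Delta^n_t(y)$ be its value at the list $((A,\psi(y)))_{A\in\A_n}$.

\begin{lem}\label{lem:local}
For every $\eta>0$,
$$
\lim_{n\to\infty}\limsup_{t\to0}|\{y\in E:\Delta^n_t(y)>\eta t\}|=0.
$$
\end{lem}

\begin{proof}
Let $Y_s=Y^B_{0,s}(0)$. Let $\mathbf{X}_s$ be the list of labels and positions at time $s$ of those of $X_1,\ldots,X_p$ that have already started. We first show that
\begin{equation}\label{eq:global}
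\lim_{p\to\infty}\limsup_{t\to0}\int_0^1\Pp\{\Delta_t(\mathbf{X}_s,Y_s)>\eta t\}\,ds=0.
\end{equation}

For $r\in[0,t)$ consider the grid $\mathcal{T}=\{0,1\}\cup([0,1]\cap(r+t\mathbb{Z}))$. Let $\tilde Y$ be a conditionally independent copy of $Y|_{\mathcal{T}}$, given $\mathbf{X}|_{\mathcal{T}}$. Both $\mathbf{X}$ and $(\mathbf{X},Y)$ are Markov in $(\F_s)$. So $(\mathbf{X},Y,\tilde Y)$ is a Markov chain on $\mathcal{T}$: in each step $\mathbf{X}$ moves first, and then $Y$ and $\tilde Y$ move independently according to their conditional laws.

The difference $Y-\tilde Y$ is a martingale of this chain, and $|Y-\tilde Y|$ is a submartingale. Consider a step $(s,s+t]$ that contains no starting time. On $\{Y_s=\tilde Y_s\}$ the conditional mean increment of $|Y-\tilde Y|$ is at least $\Delta_t(\mathbf{X}_s,Y_s)$, by Jensen's inequality. Sum over these steps and average over $r$. We get
\begin{equation}\label{eq:twocopies}
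\int_0^1\Pp\{\Delta_t(\mathbf{X}_s,Y_s)>\eta t\}ds\leq\frac1\eta\sup_r\E|Y_1-\tilde Y_1|+\int_0^1\Pp\{Y_s\neq\tilde Y_s\}ds+(p+1)t.
\end{equation}
In the last integral $\tilde Y$ corresponds to the grid that contains $s$.

For any integrable function $F$ of $\mathbf{X}|_{\mathcal{T}}$ we have $\E|Y_1-\tilde Y_1|\leq2\E|Y_1-F|$. Recall $\iota_s$ from \eqref{eq:index}. For any $\{1,\ldots,p\}$-valued function $\iota$ of $\mathbf{X}|_{\mathcal{T}}$ we have $\Pp\{Y_s\neq\tilde Y_s\}\leq2\Pp\{\iota\neq\iota_s\}$, because $Y_s=\psi^{-1}(X_\iota(s))$ when $\iota=\iota_s$. The variables $Y_1$ and $\iota_s$ are measurable with respect to the continuous processes $X_1,X_2,\ldots$ on $[0,1]$. So the best of these bounds tend to zero as $t\to0$ and then $p\to\infty$, uniformly in $r$. By Fatou's lemma \eqref{eq:twocopies} implies \eqref{eq:global}.

It remains to remove the trajectories that are not at $\psi(Y_s)$. Fix $p$, and take $n$ so large that the labels of $X_1,\ldots,X_p$ belong to $\A_n$. Let $(\mathbf{x},y)$ have the law of $(\mathbf{X}_s,Y_s)$ with $s$ uniform in $[0,1]$. Let $\mathbf{x}'$ be a conditionally independent copy of $\mathbf{x}$, given $y$. By Proposition \ref{prp:psi}(1), the conditional law of each position in $\mathbf{x}$ has no atoms other than $\psi(y)$. So almost surely $\mathbf{x}$ and $\mathbf{x}'$ have no common position other than $\psi(y)$.

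Fix such a triple $(\mathbf{x},\mathbf{x}',y)$. Let $\xi_0=(X^A_{0,t}(\psi(y)))_{A\in\A_n}$. Let $\xi_1$ and $\xi_2$ be the positions at time $t$ of the trajectories started from the entries of $\mathbf{x}$ and $\mathbf{x}'$, respectively, that are not at $\psi(y)$. There are functions $f_1,f_2$ with values in $[y-1,y+1]$ such that
\begin{align*}
\E|Y^B_{0,t}(y)-f_1(\xi_0,\xi_1)|&\leq\Delta_t(\mathbf{x},y)+o(t),\\
\E|Y^B_{0,t}(y)-f_2(\xi_0,\xi_2)|&\leq\Delta_t(\mathbf{x}',y)+o(t).
\end{align*}
By Proposition \ref{prp:joint}(2), the vectors $\xi_0,\xi_1,\xi_2$ are independent up to an error $O(t^2)$ in total variation. Let $\bar f(\xi_0)$ be the average of $f_2(\xi_0,\cdot)$ over the law of $\xi_2$. By Jensen's inequality $\E|f_1-\bar f|\leq\E|f_1-f_2|+O(t^2)$. Hence
$$
\Delta_t^n(y)\leq2\Delta_t(\mathbf{x},y)+\Delta_t(\mathbf{x}',y)+o(t).
$$
So the upper limit, as $t\to0$, of the probability that $\Delta_t^n(y)>4\eta t$ is at most twice the upper limit in \eqref{eq:global}. The density of $y$ is bounded from below on $E$, and the lemma follows.
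\end{proof}

\subsection{Distances $\rho_\eps$}

For $y\in E$ and $A\in\A_\infty$ put
$$
\rho_\eps(y;A,B)=\Q_\eps\big\{X^A_{0,s}(\psi(y))\neq\psi(Y^B_{0,s}(y))\big\}.
$$
The next lemma says that near a typical point the flow $Y^B$ is an image of one of the flows $X^A$, up to a small rate of separation.

\begin{lem}\label{lem:follow}
For every $\eta>0$,
$$
\lim_{n\to\infty}\limsup_{\eps\to0}\Big|\Big\{y\in E:\min_{A\in\A_n}\rho_\eps(y;A,B)>\eta\Big\}\Big|=0.
$$
\end{lem}

\begin{proof}
We prove the following estimate. For $k\geq1$ and $\delta>0$ there is a constant $L=L(k,\delta)$ such that, for all $n\geq k$ and every density point $y$ of $E$,
\begin{equation}\label{eq:follow}
\min_{A\in\A_n}\rho_\eps(y;A,B)\leq3\eps^{-1}\Delta^k_{2\eps}(y)+\delta+L\eps^{-1}\Delta^n_{2\eps}(y)+o(1),\quad\eps\to0.
\end{equation}
The lemma then follows from Lemma \ref{lem:local}: take $\delta=\eta/4$, then a large $k$, and then a large $n$.

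Write $x=\psi(y)$, $Y_s=Y^B_{0,s}(y)$, $X^A_s=X^A_{0,s}(x)$ and $\xi_s=(X^A_s)_{A\in\A_n}$. Let $U_s$ and $V_s$ be the coordinates of $\xi_s$ with the labels $A_-=[1-2^{-k},1)$ and $A_+=[2^{-k},1)$. If $\xi_s$ is split along a cell $C\subset S_k$, then its two values are $U_s<V_s$.

Choose a non-empty compact set $\mathcal{K}\subset\mathbb{H}$ with $\lambda(S_k)\,\mathfrak{n}(\mathbb{H}\setminus\mathcal{K})\leq\delta$. Call $(s,\omega)$ \emph{regular} if
$$
\eps^{-1/2}(U_s-x,V_s-x)\in\mathcal{K}\quad\text{and}\quad U_s,V_s\in\psi(E).
$$
By (E2), $x$ is a density point of $\psi(E)$. So Lemma \ref{lem:pair}(2) gives
\begin{equation}\label{eq:irregular}
\Q_\eps\{U_s<V_s,\ (s,\omega)\text{ is not regular}\}\leq\delta+o(1).
\end{equation}

Let $C\subset S_k$ be a cell of rank $n$. Let $H_C^-$ be the set of regular $(s,\omega)$ such that $\xi_s$ is split along $C$ and $\psi(Y_s)=U_s$. Define $H_C^+$ in the same way with $\psi(Y_s)=V_s$. Let $A\in\A_n$ be the union of $A_-$ and of those cells $C\subset S_k$ for which $\Q_\eps(H_C^+)\geq\Q_\eps(H_C^-)$.

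Suppose that $\psi(Y_s)\neq X_s^A$. By \eqref{eq:attach}, outside a set of $\Q_\eps$-measure at most $3\eps^{-1}\Delta^k_{2\eps}(y)$ we have $\psi(Y_s)=X_s^{A'}$ for some $A'\in\A_k$. By Lemma \ref{lem:split}, outside a further set of measure $o(1)$ the configuration $\xi_s$ is then split along a cell $C\subset A\triangle A'\subset S_k$. If $(s,\omega)$ is regular, it lies in $H_C^-$ when $C\subset A$, and in $H_C^+$ otherwise. In view of \eqref{eq:irregular}, it remains to show that for small $\eps$
\begin{equation}\label{eq:minority}
\sum_C\min\big(\Q_\eps(H_C^-),\Q_\eps(H_C^+)\big)\leq L\eps^{-1}\Delta_{2\eps}^n(y).
\end{equation}

The reason for \eqref{eq:minority} is that the side chosen by $Y$ at time $s$ persists until time $2\eps$, while the positions of the two clusters are mixed. Let $D_C$ be the set of configurations split along $C$ whose two values $u<v$ satisfy $\eps^{-1/2}(u-x,v-x)\in[-2,-1]\times[1,2]$. The sets $D_C$ are disjoint. We identify each of them with this unit square.

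Fix $s\leq\eps$, and condition on $\F_s$ at a point of $H_C^-$. The following statements hold for small $\eps$, uniformly in $s$ and in the point.
\begin{enumerate}
\item[(a)] Until they meet, $U$ and $V$ are independent Brownian motions with drifts. So the law of $\eps^{-1/2}(U_{2\eps}-x,V_{2\eps}-x)$ dominates $a$ times the Lebesgue measure on the square, where $a>0$ depends only on $\mathcal{K}$.
\item[(b)] With probability $1-o(1)$, every coordinate of $\xi$ that coincides with $U$ or $V$ at time $s$ coincides with the same trajectory at time $2\eps$. This is Lemma \ref{lem:pair}(1).
\item[(c)] With probability $1-o(1)$ we have $|(Y_{2\eps}-y)-(U_{2\eps}-x)|\leq\sqrt\eps/2$. Indeed, $Y_s\in E$ since $\psi$ is injective. By (E2), $Y_s-y=U_s-x+o(\sqrt\eps)$. By (E1) and \eqref{eq:means}, the increments of $Y$ and $U$ over $[s,2\eps]$ differ by $o(\sqrt\eps)$ in $L^2$.
\end{enumerate}
The same statements hold on $H_C^+$, with $V$ in place of $U$ in (c).

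Let $f$ be a Borel function of the configuration. Suppose that $f\geq y$ on at least half of the square $D_C$. By (a)--(c), on $H_C^-$ the event
$$
\xi_{2\eps}\in D_C,\qquad f(\xi_{2\eps})\geq y,\qquad Y_{2\eps}\leq y-\sqrt\eps/2
$$
has conditional probability at least $a/4$. Averaging over $s\in[0,\eps]$, we get
$$
\E\big[|Y_{2\eps}-f(\xi_{2\eps})|\,1_{\xi_{2\eps}\in D_C}\big]\geq\frac{a\eps}{8}\,\Q_\eps(H_C^-).
$$
Otherwise $f<y$ on at least half of the square, and the same bound holds with $H_C^+$. Sum over $C$ and take the infimum over $f$. This proves \eqref{eq:minority} with $L=8/a$.
\end{proof}

\subsection{Comparison of drifts}

The mapping $\psi$ may be too rough for a direct comparison of mean displacements. Instead we compare the antisymmetric parts of transition densities, in which the roughness cancels.

\begin{prp}\label{prp:key}
For $\eta>0$ let $E(n,\eps,\eta)$ be the set of $y\in E$ for which some $A\in\A_n$ satisfies
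\begin{equation}\label{eq:key}
\rho_\eps(y;A,B)\leq\eta,\qquad|b(A)-b'(B)|\leq\eta.
\end{equation}
Then $\lim_{n\to\infty}\limsup_{\eps\to0}|E\setminus E(n,\eps,\eta)|=0$.
\end{prp}

\begin{proof}
Fix $n$ and $\delta\in(0,\eta)$. Let $A_\eps(y)$ be the first minimizer of $\rho_\eps(y;\cdot,B)$ in $\A_n$, and put $b_y=b(A_\eps(y))$. Let $G$ be the set of $y\in E$ where the minimum is at most $\delta$ and $b_y>b'(B)+\eta$. We show that
\begin{equation}\label{eq:G}
\limsup_{\eps\to0}|G|^3\leq\mathrm{const}\cdot\delta/\eta,
\end{equation}
with a constant independent of $n$. The same bound holds for the set where $b_y<b'(B)-\eta$. Since $\delta$ is arbitrary, the result then follows from Lemma \ref{lem:follow}.

Put $r_\eps^\beta(z)=\eps^{-1}\int_0^\eps g_s(z-\beta s)ds$ and $r=r_1^0$. The function $r$ is even, positive and continuous. For bounded $\beta$ and $|z|\leq2\sqrt\eps$,
\begin{equation}\label{eq:density}
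r_\eps^\beta(z)=\eps^{-1/2}r(z/\sqrt\eps)\,(1+\beta z+O(\eps)).
\end{equation}
For $y,y'\in E$ define
$$
e(y,y')=r_\eps^{b'(B)}(y'-y)-r_\eps^{b_y}(\psi(y')-\psi(y)).
$$
Let $S\subset E$ be Borel. Since $\psi$ is injective and preserves measure on $E$, the integral $\int_Se(y,y')dy'$ is the average over $s\leq\eps$ of
$$
\Pp\{\psi(Y^B_{0,s}(y))\in\psi(S)\}-\Pp\{X_{0,s}^{A_\eps(y)}(\psi(y))\in\psi(S)\}.
$$
Hence $\int_E|e(y,y')|dy'\leq2\delta\sqrt\eps$ for $y\in G$.

Let $w=(y'-y)/\sqrt\eps$. By (E2) and \eqref{eq:density}, uniformly in $y,y'\in E$ with $|w|\leq1$,
$$
e(y,y')-e(y',y)=w\,r(w)\,(2b'(B)-b_y-b_{y'})+o(1).
$$
Integrating over $y,y'\in G$, we get
$$
2\eta\min_{[0,1]}r\iint_{G\times G}|w|1_{|w|\leq1}\,dy\,dy'\leq4\delta\sqrt\eps+o(\sqrt\eps).
$$
Cover $E$ by at most $2/\sqrt\eps$ disjoint intervals of length $\sqrt\eps$, and let $G_i$ be their intersections with $G$. We have $\int_{G_i}|y'-y|dy'\geq|G_i|^2/4$ for all $y$. So the double integral is at least
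$$
\frac{1}{4\sqrt\eps}\sum_i|G_i|^3\geq\frac{\sqrt\eps}{16}|G|^3,
$$
and \eqref{eq:G} follows.
\end{proof}

\subsection{Relabelling $\Phi$}\label{subsec:Phi}

Enumerate by $i\geq1$ the pairs $(B,\eta)$ with $B\in\A'_\infty$ and $1/\eta\in\mathbb{N}$. For the $i$-th pair choose $n_i$ so that the upper limit in Proposition \ref{prp:key} is less than $2^{-i-2}|E|$. Then there are $\eps_l\to0$ and $y_l\in E$ such that, for every $i\leq l$, the inequalities \eqref{eq:key} for the $i$-th pair hold at $(y_l,\eps_l)$ with some $A\in\A_{n_i}$.

Suppose that $\F^{K'}_{s,t}=\F^K_{s,t}$. Then the preceding arguments also apply with $K$ and $K'$ interchanged, with $\psi^{-1}$ and $\psi(E)$ in place of $\psi$ and $E$. The quantity $\rho_\eps$ is the same for both directions. So in this case we can impose on $(y_l,\eps_l)$ the symmetric conditions as well: for each $A\in\A_\infty$ and $\eta$, the inequalities \eqref{eq:key} hold for large $l$ with some $B$ from a fixed finite family.

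Attach the process $X^A_{0,s}(\psi(y_l))$ to $A\in\A_\infty$, and the process $\psi(Y^B_{0,s}(y_l))$ to $B\in\A_\infty'$. The $\Q_{\eps_l}$-measure of the set where two of these processes differ is a pseudometric on the disjoint union $\A_\infty\sqcup\A'_\infty$. Along a subsequence it converges pointwise to a $[0,\infty]$-valued pseudometric $\rho$. By Lemma \ref{lem:pair}(2) and injectivity of $\psi$, we have $\rho=\kappa d$ on $\A_\infty$ and $\rho=\kappa d'$ on $\A'_\infty$.

The families $\A_{n_i}$ are finite. So for each $B\in\A'_\infty$ there are $A_m\in\A_\infty$ with $\rho(A_m,B)\to0$ and $b(A_m)\to b'(B)$. The sequence $(A_m)$ is Cauchy in $\A$. Denote its limit by $T(B)$. The mapping $T$ extends to an isometric embedding
$$
T:(\A',d')\to(\A,d),\qquad b\circ T=b'.
$$
If the $\sigma$-fields of $K$ and $K'$ coincide, the symmetric conditions show that the image of $T$ is dense. It is also complete, so in this case $T$ is onto.

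Since $2\lambda(A\setminus A')=d(A,A')+b(A)-b(A')$, the mapping $T$ preserves inclusions modulo null sets. Put $A_*=T(A_0)$. For Borel $S$ with $\lambda'(S)<\infty$ define $T_0(S)=T(A_0\triangle S)\triangle A_*$. The mapping $T_0$ is isometric and $T_0(\varnothing)=\varnothing$, so
$$
\lambda(T_0(S)\cap T_0(S'))=\lambda'(S\cap S').
$$
Hence $T_0$ preserves measures, inclusions, disjointness and countable unions.

Let $S_*\subset(0,1)$ be the essential union of all sets $T_0(S)$. A $\sigma$-homomorphism of Borel sets into a measure algebra is induced by a Borel mapping \cite[Th.~15.9]{Kechris}. So there is $\Phi:S_*\to(0,1)$ that maps $\lambda|_{S_*}$ to $\lambda'$ and satisfies $T_0(S)=\Phi^{-1}(S)$. Put $\Phi=1_{A_*}$ outside $S_*$. Then \eqref{eq:image} holds.

Because $T$ preserves inclusions, $T_0(S)\subset A_*$ when $S\subset A_0$, and $T_0(S)\cap A_*=\varnothing$ when $S\cap A_0=\varnothing$. Therefore $\{\Phi\geq\frac12\}=A_*$ modulo a null set, and
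$$
b(\{\Phi\geq\tfrac12\})=b(T(A_0))=b'([\tfrac12,1)).
$$
By Remark \ref{rem:level}, $\Phi$ is a relabelling. If $T$ is onto, then $S_*$ has full measure and $T_0$ extends to an isomorphism of the measure algebras of $\lambda'$ and $\lambda$. The Borel mapping that induces the inverse isomorphism is inverse to $\Phi$ almost everywhere, so $\Phi$ is invertible. Theorem \ref{thm:nec} is proved. \qed

\end{document}
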